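\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\oo}{\mathfrak o}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathscr K}
\newcommand{\oG}{\overline G}
\newcommand{\oM}{\overline M}
\newcommand{\oT}{\overline T}
\newcommand{\oexp}{\operatorname{\overline{exp}}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\av}{\mathrm{av}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\inv}{\operatorname{inv}}
\DeclareMathOperator*{\Mean}{Mean}

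\begin{document}

\title[Theta representations in every residue characteristic]{The stable wave front set of theta representations in every residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stable wave front set of the theta representations of an arbitrary Brylinski--Deligne cover of a split reductive $p$-adic group. There is no condition on $p$, which may divide the degree of the cover. This removes the hypotheses on $p$ from a theorem of Karasiewicz--Okada--Wang. We also find all the stable orbits that occur in the local character expansion, averaged over the adjoint group. The proof has two global inputs. A comparison of trace formulas writes the germ of the character as a positive sum of endoscopic transfers. Poisson summation on the Lie algebra then reads off the orbit of each summand at a complex place.
\end{abstract}

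\maketitle

\section{Introduction}

The main result of this paper is a formula for the stable wave front set of theta representations, valid for every Brylinski--Deligne cover of a split reductive group over every $p$-adic field. We first recall the problem, and then give the precise statement and a sketch of the argument.

Theta representations are the analogues, for covering groups, of the trivial representation. Their wave front sets control which Fourier coefficients a higher theta function can have. Gao--Tsai \cite[Conjecture 2.5]{GT22} predicted the stable wave front set for tame covers. Karasiewicz--Okada--Wang \cite{KOW} proved the prediction when $p$ is large in terms of the root datum and the ramification of the field. Their proof passes through parahoric subgroups. It needs the cover to split over pro-$p$ groups, and the character expansion to hold on all topologically nilpotent elements. Neither is available in general. On the other hand, every global $n$-fold cover with $n>1$ has wild places.

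We now fix enough notation to state the theorem. Let $F$ be a finite extension of $\mathbb Q_p$ containing the group $\mu_n$ of $n$-th roots of unity, with normalized absolute value $|\cdot|$. Let $G$ be a split connected reductive group with split maximal torus $T$, roots $\Phi$, simple roots $\alpha_1,\dots,\alpha_r$ and Weyl group $W$. Let $\oG$ be an $n$-fold Brylinski--Deligne cover of $G(F)$ with quadratic form $Q$. Put
\[
n_\alpha=n/\gcd(n,Q(\alpha^\vee)),\qquad n_i=n_{\alpha_i},\qquad N=n_1\cdots n_r .
\]
An irreducible genuine representation $\pi$ of $\oT$ is \emph{exceptional} if the standard lift $h_{\alpha_i}(a^{n_i})$ of $\alpha_i^\vee(a^{n_i})$ acts by $|a|$ for all $i$ and all $a\in F^\times$. The \emph{theta representation} $\Theta=\Theta(\pi)$ is the Langlands quotient \cite{BJ13} of the normalized principal series of $\pi$. This includes the representations $\Theta(\pi^\dagger,\nu)$ of \cite{KOW}. Let $\nu$ be a real weight with $\nu(\alpha_i^\vee)=1/n_i$, and let $W_\nu$ be the Weyl group of $\{\alpha:\nu(\alpha^\vee)\in\Z\}$.

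Near the identity the character of $\Theta$ is $\sum_\OO c_\OO\hat I_\OO$, a combination of Fourier transforms of nilpotent orbital integrals. The stable wave front set $\WF^s(\Theta)$ consists of the maximal stable orbits containing some $\OO$ with $c_\OO\ne0$. Let $c^\av_\OO$ be the average of $c_{g\OO}$ over $g\in G_\ad(F)$. If $G$ has connected center then $c^\av_\OO=c_\OO$. We identify stable orbits with complex orbits.

Let $\KK$ be the group of homomorphisms $\kappa:\Z\Phi^\vee\to\mu_n$ with $\kappa(\alpha^\vee)^{n_\alpha}=1$ for all $\alpha$. For $\kappa\in\KK$ let $\Phi_\kappa=\{\alpha:\kappa(\alpha^\vee)=1\}$, let $W_\kappa$ be its Weyl group, and put
\[
\OO_\kappa=\OO_{\rm Spr}(j_{W_\kappa}^W\sgn),\qquad
m_\kappa=\prod_{\alpha\in\Phi^+\setminus\Phi_\kappa}|1-\kappa(\alpha^\vee)|\prod_{\alpha\in\Phi^+\cap\Phi_\kappa}|n_\alpha|^{-1}.
\]
Here $j$ is truncated induction and $\OO_{\rm Spr}$ is the orbit given by the Springer correspondence, with $\sgn\mapsto\{0\}$. Finally, $E_\kappa$ is the transfer of the constant function $1$ from the split endoscopic Lie algebra with roots $\Phi_\kappa$; see \eqref{Ekappa}.

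\begin{theorem}[Theorem \ref{Main}]\label{MainIntro}
Let $p$, $n$ and $\oG$ be arbitrary, and let $\Theta=\Theta(\pi)$ be a theta representation of $\oG$. Then
\begin{equation}\label{WFIntro}
\WF^s(\Theta)=\OO_{\rm Spr}(j_{W_\nu}^W\sgn).
\end{equation}
Moreover, the stable orbits containing some $\OO$ with $c^\av_\OO\neq0$ are exactly the $\OO_\kappa$ with $\kappa\in\KK$, and
\begin{equation}\label{GermIntro}
\sum_\OO c^\av_\OO\,\hat I_\OO=\frac{\dim\pi}{N\,\#W}\sum_{\kappa\in\KK}\#W_\kappa\;m_\kappa\,E_\kappa .
\end{equation}
\end{theorem}

So the stable orbits do not depend on $F$, although for wild covers the coefficients do. For example, for the double cover of $\mathrm{SL}_2$ the right side of \eqref{GermIntro} is $\frac1{2|2|}+\frac{|2|}4E$, where $E$ is the germ of a principal series. Since $4/|2|=[F^\times:F^{\times2}]$, this agrees with the fact that an even Weil representation is generic for exactly one square class of additive characters. When $n$ is prime to the bad primes of $\Phi$, we also determine the rational orbits with $c^\av_\OO\ne0$ (Corollary \ref{Rational}).

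As mentioned, \eqref{WFIntro} is the main theorem of \cite{KOW} when the cover is tame and $p$ is large. That paper lists the earlier special cases, among them the work of Savin and of Cai \cite{Cai19} in type $A$. Gao--Wang \cite{GW26} have since treated other Iwahori-spherical representations and some leading coefficients, again for tame covers and large $p$. The orbit in \eqref{WFIntro} is tabulated in \cite{GLT}. From \cite{KOW} we use one result, a combinatorial inequality between complex nilpotent orbits.

There are three steps in the proof.
\begin{enumerate}
\item We compare the trace formula of $\oG$ with that of a linear group, and deduce that an explicit function $D$ on $\oG$ is a virtual character.
\item We identify $D$ by means of its Jacquet modules and their elliptic norms. Restricting it to a neighborhood of $1$ gives \eqref{GermIntro}.
\item We show that the Fourier transform of $E_\kappa$ is carried by $\OO_\kappa$. Over $\C$ this follows from a theorem of Hotta--Kashiwara \cite{HK84}, and we carry it to $F$ by Poisson summation.
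\end{enumerate}
The shape of $D$, and the use of the trace formula to obtain it, go back to the work of Flicker--Kazhdan \cite{FK86} on $\mathrm{GL}_r$. Stable conjugacy in covers of symplectic groups is due to Adams \cite{Ada98} and Li \cite{Li20}. Endoscopic transfer factors also appear in the depth-zero characters of tame covers studied by Le--Zhao \cite{LZ26}. Step (3) is a case of Assem's conjectures \cite{Ass98} on the transfer of nilpotent orbital integrals, which Waldspurger \cite{Wal01} proved for unramified classical groups and large $p$. Our use of Poisson summation is modeled on \cite{Wal97}.

Section \ref{Prelim} constructs stable conjugacy in covers and states the results that we quote. Section \ref{Theta} carries out steps (1) and (2). Section \ref{Comp} carries out step (3) and finishes the proof.

We close with a word on what is not proved. When $\Phi_\kappa$ is not a Levi subsystem we do not compute the coefficients of $E_\kappa$ on the individual rational orbits. Also, the theorem shows that all finite places give the same upper bound for the wave front set of a global theta representation, but we do not show that this bound is attained.

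\section{Preliminaries}\label{Prelim}

Let $\varpi$ be a uniformizer of $F$ and $(\cdot,\cdot)$ the $n$-th Hilbert symbol. We fix an embedding $\mu_n\subset\C^\times$. Representations are genuine and test functions are anti-genuine. We write $i_M$ and $r_M$ for normalized induction and Jacquet functors, and $\Gamma$ for the absolute Galois group of the field at hand. ``Regular'' means regular semisimple, except when it is applied to unipotent or nilpotent elements.

Until Subsection \ref{End}, $G$ is semisimple and simply connected. Let $U$ be the positive unipotent subgroup, $Y$ the coroot lattice, $Y_\ad=\bigoplus\Z\omega_i^\vee$ the coweight lattice, and $S=T/Z(G)$. Let $w_*=s_1\cdots s_r$ be the Coxeter element. The vectors $(1-w_*)\omega_i^\vee=s_1\cdots s_{i-1}\alpha_i^\vee$ are unitriangular in the simple coroots, so
\begin{equation}\label{Cox}
(1-w_*)Y_\ad=Y .
\end{equation}

For a Levi subgroup $M$ put $d_M(\gamma)=\prod_{\alpha\in\Phi_M}|1-\alpha(\gamma)|^{1/2}$, and put $d=d_G$. Let $\chi:G\to\CC=T/W$ be the characteristic map. Over a local field, a regular fiber of $\chi$ carries the measure given by the quotient of the integral volume forms of $G$ and $\CC$. We call the resulting integral the \emph{fiber integral}; it is $d$ times the stable orbital integral. We use the same terminology for other groups and for Lie algebras.

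\subsection{Covering groups}

Let $x_\alpha(a)\in\oG$ be the canonical lifts of the root elements. Put $w_\alpha(a)=x_\alpha(a)x_{-\alpha}(-a^{-1})x_\alpha(a)$ and $h_\alpha(a)=w_\alpha(a)w_\alpha(-1)$, and abbreviate the subscript $\alpha_i$ to $i$. The group $G_\ad(F)$ acts on $\oG$, and for $s\in S(F)$ we have \cite[\S4]{BD01}
\begin{equation}\label{Rel}
\begin{gathered}
{}^sw_\alpha(a)=w_\alpha(\alpha(s)a),\qquad h_i(a)h_i(b)=(a,b)^{Q(\alpha_i^\vee)}h_i(ab),\\
[\omega_i^\vee(a),h_j(b)]=(a,b)^{\delta_{ij}Q(\alpha_j^\vee)}.
\end{gathered}
\end{equation}
Hence $T^\flat=\{\prod_ih_i(a_i^{n_i})\}$ is a central subgroup of $\oT$ which injects into $T(F)$, and $\mu_nT^\flat$ is the set of fixed points of $S(F)$ on $\oT$. The $w_j(1)$ normalize $T^\flat$, since $w_j(1)zw_j(1)^{-1}=h_j(\alpha_j(z))^{-1}z$ and $\alpha_j(z)$ is an $n_j$-th power for $z\in T^\flat$. Every character of $\oT/\mu_nT^\flat$ is the commutator with an element of $S(F)$. Therefore $S(F)$ permutes the finitely many exceptional representations transitively.

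We need Deligne's functorial description of the cover \cite{Del96}. For a scheme $X$ over $\Z[1/n,\mu_n]$ write $H^i(X)=H^i_{\text{\'et}}(X,\mu_n^{\otimes2})$. The form $Q$ defines a class $\omega\in H^3(G)$, trivial at the identity, whose value on $\mathrm{SU}(2)_\alpha\subset G(\C)$ is $\pm Q(\alpha^\vee)$. Represent it by a cocycle. The pairs consisting of $g\in G(X)$ and a primitive of $g^*\omega$ modulo coboundaries form a group $\oG(X)$. It has an action of $G_\ad(X)$ and sits in a functorial exact sequence
\begin{equation}\label{Del}
1\to H^2(X)\to\oG(X)\to G(X)\xrightarrow{g\mapsto g^*\omega}H^3(X),
\end{equation}
with $H^2(X)$ central. For $X=\operatorname{Spec}F$ we recover $\oG$. For the ring of integers $\oo$, when $p\nmid n$, we get the splitting over $G(\oo)$. For a totally imaginary number field $k$, the group $\oG(k)$ maps onto the canonical copy of $G(k)$ in the adelic cover.

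On an invariant neighborhood of the nilpotent cone in $\g(F)$ we define $\oexp X=y^n$, where $y\in\oG$ is any lift of $\exp(X/n)$. This map is continuous and $G_\ad(F)$-equivariant. It agrees near $0$ with any local splitting, and on nilpotent elements with the canonical lift.

\subsection{The modified root datum}

Let $G'$ be the split simply connected group with roots $\alpha'=\alpha/n_\alpha$ and coroots $n_\alpha\alpha^\vee$. A prime marks objects attached to $G'$. Thus $Y'=\bigoplus\Z n_i\alpha_i^\vee$ and $Y'_\ad=\bigoplus\Z n_i\omega_i^\vee$.

Put $G^+=G\rtimes S$, with projection $\det:G^+\to S$. Its center is a split torus and its derived group is $G$. If $R\subset G$ is a maximal torus, let $R^+$ be its centralizer in $G^+$. The inclusion $Y'\oplus Y'_\ad\subset Y\oplus Y_\ad$ gives a $W$-equivariant isogeny $\iota:T'^+\to T^+$. Let $A^+$, $A$ and $A_0$ be its kernels on $T'^+$, $T'$ and $S'$. These are constant groups of orders $N^2$, $N$ and $N$. By twisting we get $\iota:R'^+\to R^+$ and $\iota:R'\to R$, with kernels $A_R^+$ and $A_R$.

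For $s\in A_0$ let $\CC_s$ be the fiber of $\det:T'^+/W\to S'$ over $s$. It is an affine space, with a finite map $\iota:\CC_s\to\CC$. Let $K\supset\mu_n$ be a field of characteristic $0$, and let $\gamma\in G(K)$ be regular with centralizer $R$. We write $\delta\mapsto\gamma$ if $\delta\in R'^+(K)$ and $\iota\delta=\gamma$. These $\delta$ correspond bijectively to the $K$-points $b$ of $\coprod_s\CC_s$ over $\chi(\gamma)$.

Suppose that $\delta\in R'^+$ and that $\iota\delta$ centralizes a connected reductive subgroup $M\supset R$ of $G$. Define
\[
\kappa_\delta(\alpha^\vee)=\alpha'(\delta)^{\pm n_\alpha Q(\alpha^\vee)/n}\in\mu_{n_\alpha}\qquad(\alpha\in\Phi_M).
\]
The sign is universal and is fixed by Proposition \ref{Stable}(4). As $\alpha^\vee\mapsto Q(\alpha^\vee)\alpha$ is linear, $\kappa_\delta$ is a character of $\Z\Phi_M^\vee$. The exponent is prime to $n_\alpha$, so $\kappa_\delta(\alpha^\vee)$ and $\alpha'(\delta)$ have the same order. In particular $\zeta\mapsto\kappa_\zeta$ is a $W$-equivariant surjection $A^+\to\KK$ with kernel of order $N$. The stabilizer of $\zeta$ in $W$ is $W_{\kappa_\zeta}$, because $G'$ is simply connected.

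\subsection{Stable conjugacy}

Let $K\supset\mu_n$ be $p$-adic, complex, or a totally imaginary number field, so that $H^3(K)=0$.

\begin{proposition}\label{Stable}
Let $R\subset G$ be a maximal torus over $K$. Let $\delta\in R'^+(K)$ with $\gamma=\iota\delta\in R(K)$, and let $\bar\gamma\in\oG(K)$ lift $\gamma$. There is a lift $g\mapsto\Ad_\delta(g)\bar\gamma$ in $\oG(G/R)$ of the map $g\mapsto g\gamma g^{-1}$, compatible with extension of $K$ and with multiplication of $\bar\gamma$ by $H^2(K)$, whose values at $K$-points have the following properties.
\begin{enumerate}
\item $\Ad_\delta(g_2g_1)=\Ad_{g_1\delta}(g_2)\Ad_\delta(g_1)$.
\item $\Ad_{\delta_1\delta_2}(g)(\bar\gamma_1\bar\gamma_2)=\Ad_{\delta_1}(g)\bar\gamma_1\cdot\Ad_{\delta_2}(g)\bar\gamma_2$.
\item If $g$ is the image of $h\in G_\ad(K)$, then $\Ad_\delta(g)\bar\gamma={}^h\bar\gamma$.
\item Suppose that $K$ is $p$-adic, $\gamma$ centralizes $M\supset R$, and $g\in(M/R)(K)$. Then $\Ad_\delta(g)\bar\gamma=\langle\kappa_\delta,\inv g\rangle^{-1}\bar\gamma$.
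\end{enumerate}
In (4), $R_{M,\rm sc}$ is the preimage of $R$ in $M_{\rm sc}$, the class of $g$ is $\inv g\in H^1(K,R_{M,\rm sc})$, and the pairing is that of Tate--Nakayama.
\end{proposition}

\begin{proof}
For pointed geometrically connected varieties $X_1,X_2$, let $H^i(X_1\wedge X_2)$ be the direct summand of $H^i(X_1\times X_2)$ of classes vanishing on both axes. Call a map or a lift on $X_1\times X_2$ \emph{normalized} if it is $1$ on both axes. Suppose that $X_2$ is geometrically simply connected. By K\"unneth and Hochschild--Serre, $H^2(X_1\wedge X_2)=0$, and $H^3(X_1\wedge X_2)$ injects into the same group over $\overline K$. So by \eqref{Del} a normalized map to $G$ has at most one normalized lift, and it has one if it kills $\omega$ over $\overline K$.

We apply this to
\[
\varphi:R'^+\times G/R\to G,\qquad\varphi(\delta,g)=g\,\iota(\delta)\,g^{-1}\iota(\delta)^{-1}.
\]
Work over $\C$. Let $y\in X_*(R'^+)\otimes\mathbb R$ satisfy $\alpha(y)\in\Z$. Consider the product of the path $\exp(2\pi ity)$, $0\le t\le1$, with the sphere $\mathrm{SU}(2)_\alpha/\mathrm U(1)\subset G/R$. On it $\varphi$ is the commutator $[g,\alpha^\vee(e^{\pi it\alpha(y)})]$. This sends the boundary to $1$. It has degree $\pm\alpha(y)$ as a map to $\mathrm{SU}(2)_\alpha$, because the conjugacy classes of $\alpha^\vee(e^{\pi it})$, $0\le t\le 1$, sweep out that group once. So the value of $\varphi^*\omega$ on this product is
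\begin{equation}\label{Degree}
\pm\alpha(y)Q(\alpha^\vee)\bmod n .
\end{equation}
If the path is a loop then $n_\alpha$ divides $\alpha(y)$, and the value is $0$. The spheres generate $H_2(G/R)$, so $\varphi$ has a unique normalized lift $\bar\varphi$. Put $\Ad_\delta(g)\bar\gamma=\bar\varphi(\delta,g)\bar\gamma$.

For fixed $g_1$, the identities
\[
\varphi(\delta,gg_1)\varphi(\delta,g_1)^{-1}=\varphi(g_1\delta,g),\qquad
\varphi(\delta_1\delta_2,g)=\varphi(\delta_1,g)\cdot{}^{\iota\delta_1}\varphi(\delta_2,g)
\]
also hold for $\bar\varphi$, by uniqueness. This gives (1) and (2).

By (1) it suffices to prove (3) for $h$ in a root subgroup and for $h\in S(K)$. For $h=x_\alpha(t)$ both sides lie in $\oG(\mathbb A^1_K)$ and agree at $t=0$. They are equal since $H^2(\mathbb A^1_K)=H^2(K)$.

Now let $h\in S$. The commutator map $S\times G\to G$ has a unique normalized lift $\lambda$, because $G$ is $2$-connected. Joining $\gamma$ to $1$ by a polynomial path shows as before that $\lambda(h,\gamma)\bar\gamma={}^h\bar\gamma$. For $\delta\in R'^+$ write $\iota\delta=g_\delta\cdot\det(\iota\delta)$ with $g_\delta\in G$, so that $\varphi(\delta,h)=[h,g_\delta]$. We claim that $\bar\varphi(\delta,h)=\lambda(h,g_\delta)$ on $R'^+\times S$. The ratio lies in $H^2(R'^+\wedge S)$, which injects into the same group over $\overline K$. Over $\overline K$ the torus $R$ is joined to $T$ by a family $x(t)Tx(t)^{-1}$ with $x\in G(\overline K[t])$. Both lifts are defined in the family, so by homotopy invariance we may assume $R=T$. Then $\bar\varphi(\delta,h)=1$, as $h$ maps to the base point of $G/T$. Also $\lambda(h,g_\delta)=1$: by \eqref{Rel}, $\lambda$ is given on $S\times T$ by the symbols $(a_i,b_i)^{Q(\alpha_i^\vee)}$, and the $i$-th coordinate of $g_\delta$ is an $n_i$-th power. This proves (3).

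In (4) the map $\varphi(\delta,\cdot)$ is $1$ on $M/R$, so $\bar\varphi(\delta,\cdot)$ is a class in $H^2(M/R)$ vanishing at the base point. Since $M/R$ is simply connected, such a class is determined by its values on the spheres for $\alpha\in\Phi_M$. Write $\delta=\exp(2\pi iy)$ over $\C$. As $\bar\varphi$ is a primitive of $\varphi^*\omega$, Stokes' formula shows that these values are given by \eqref{Degree}, that is, by $\kappa_\delta^{\pm1}$. The same values are taken by the image of the torsor $M_{\rm sc}\to M/R$ under
\[
H^1(M/R,R_{M,\rm sc})\to H^2(M/R,\Z\Phi_M^\vee\otimes\mu_n)\xrightarrow{\kappa_\delta^{\pm1}}H^2(M/R).
\]
So the two classes agree. Evaluating at $g$ gives the Tate--Nakayama pairing.
\end{proof}

\subsection{Endoscopy for Lie algebras}

Let $\kappa\in\KK$, and let $H$ be the split group with maximal torus $T$ and roots $\Phi_\kappa$. Put $\mathfrak c=\mathfrak t/W$ and $\mathfrak c_\kappa=\mathfrak t/W_\kappa$. Let $K$ be a local field and $X\in\g(K)$ a regular element, with centralizer $R$. A point $b\in\mathfrak c_\kappa(K)$ over the image of $X$ transports $\kappa$ to an element $\kappa_b\in\widehat R^\Gamma$ of the dual torus. Let $\inv X\in H^1(K,R)$ be the position of $X$ relative to a Kostant section.

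Since $G^+$ has connected center, the stabilizer in $W$ of any lift of $\kappa$ to $\widehat{T^+}$ is $W_\kappa$. So $\kappa_b$ lifts to a $\Gamma$-fixed element of $\widehat{R^+}$. Hence $\langle\kappa_b,\inv X\rangle$ is $G_\ad(K)$-invariant and independent of the Kostant section. Let $I^\kappa_b(\phi)$ be the fiber integral of $\langle\kappa_b,\inv X\rangle\phi(X)$, and put
\begin{equation}\label{Ekappa}
E_\kappa(X)=\sum_b\langle\kappa_b,\inv X\rangle\prod_{\alpha:\ \kappa_b(\alpha^\vee)\ne1}|\alpha(X)|^{-1/2}.
\end{equation}
For suitable Haar measures $E_\kappa(\phi):=\int E_\kappa\phi$ equals $\int_{\mathfrak c_\kappa(K)}I_b^\kappa(\phi)\,db$. On a reductive Lie algebra we take $E_\kappa$ to be constant along the center.

By \cite{Kot99} the factor $\langle\kappa_b,\inv X\rangle$ is the Langlands--Shelstad transfer factor, and the same holds for any quasi-split group. The following is therefore the usual transfer theorem and fundamental lemma.

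\begin{theorem}[\cite{Wal97,Ngo10,CHL11}]\label{Endo}
Let $K$ be $p$-adic.
\begin{enumerate}
\item For every $\phi\in C_c^\infty(\g(K))$ there is $\phi^H\in C_c^\infty(\mathfrak h(K))$ whose fiber integral at each $G$-regular $b$ is $I_b^\kappa(\phi)$.
\item Let $M$ be an unramified group and let $p$ be large in terms of its rank. Put $1_M=1_{\mathfrak m(\oo)}/\operatorname{vol}M(\oo)$. For an unramified endoscopic datum $(\kappa,M_1)$, the $\kappa$-fiber integrals of $1_M$, normalized by an integral Kostant section, are the fiber integrals of $1_{M_1}$. If $M_1$ and $M_2$ are unramified with isogenous root data, then $1_{M_1}$ and $1_{M_2}$ have the same fiber integrals.
\end{enumerate}
\end{theorem}

Here isogenous means that the rational cocharacter spaces are identified, compatibly with $\Gamma$, so that the roots correspond up to scalars, and so do the coroots.

\subsection{Characters}\label{Chars}

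The following facts hold for covers in every residue characteristic. Characters are locally integrable and have a local character expansion \cite[\S4]{Li12}. If $\OO$ is maximal among the orbits with $c_\OO\ne0$, then $c_\OO>0$ \cite{MW87,Pat15}. For a standard Levi subgroup $M$ and an irreducible $\tau$ we have Casselman's formula
\begin{equation}\label{Cass}
d(m)\,\tau(\bar m)=d_M(m)\,(r_M\tau)(\bar m)\quad\text{if }|\alpha(m)|<1\text{ for all }\alpha\in\Phi^+\setminus\Phi_M .
\end{equation}
The proof in \cite{Cas77} uses only small compact open subgroups and applies to covers, as in \cite{FK86}.

A \emph{virtual character} is a formal complex combination of irreducible representations in which only finitely many terms have vectors fixed by any given open subgroup. It defines a distribution, which determines it. Its Jacquet modules are again virtual characters.

Let $\Lambda$ be a torsion-free discrete central subgroup of $\oM$ which is cocompact in the center. For genuine invariant functions $E_1,E_2$ on $\oM/\Lambda$ with $d_ME_i$ locally bounded put
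\[
\langle E_1,E_2\rangle=\sum_R\frac1{\#W(M(F),R(F))}\Mean_{R(F)}\ d_M^2E_1\overline{E_2}.
\]
The sum is over the conjugacy classes of elliptic maximal tori of $M$, and the mean is taken over the compact group $R(F)/\Lambda$. The next theorem is due to Kazhdan \cite{Kaz86} and Arthur \cite{Art93} for linear groups. It rests on the local trace formula, the density of characters and the trace Paley--Wiener theorem, which for covers are in \cite[\S5]{Li12} and \cite[\S3]{Li14}.

\begin{theorem}\label{Ell}$ $
\begin{enumerate}
\item Let $\rho$ be an irreducible square-integrable representation of $\oM/\Lambda$. Then $\langle\rho,\rho\rangle=1$. There is a test function $\phi_\rho$ with $\int E\phi_\rho=\langle E,\rho\rangle$ for all $E$ as above, whose trace vanishes on every irreducible representation with cuspidal support different from that of $\rho$.
\item The non-elliptic regular orbital integrals of a test function vanish if and only if its traces on properly induced representations vanish.
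\item A finite combination of characters which vanishes on the regular elliptic set is a combination of properly induced characters.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{Vanish}
Let $E$ be a virtual character of $\oM/\Lambda$ given by a function as above. If $\langle E,E\rangle=0$ and all proper Jacquet modules of $E$ vanish, then $E=0$.
\end{lemma}

\begin{proof}
The test functions in Theorem \ref{Ell}(2) are killed by $E$ and preserved by the Bernstein projectors. So each Bernstein component $E_0$ of $E$ vanishes on the elliptic set. Let $\mathscr R^j$ be the span of the characters induced from Levi subgroups of corank $j$. By Theorem \ref{Ell}(3), $E_0\in\mathscr R^1$. Consider $\sum_Li_Lr_L$, summed over the standard $L$ of corank $j$. By the geometric lemma it preserves $\mathscr R^{j+1}$, and modulo $\mathscr R^{j+1}$ it multiplies each character induced from corank $j$ by a positive integer. So it is injective on $\mathscr R^j/\mathscr R^{j+1}$. For $j\geq1$ it kills $E_0$. Hence $E_0$ lies in every $\mathscr R^j$, and is zero.
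\end{proof}

\subsection{Trace formulas}

Let $k\supset\mu_n$ be a totally imaginary number field with adeles $\A$.

\begin{theorem}[{\cite[\S7]{Art88}, \cite{Li14}, \cite{Mul89,Ji98}}]\label{STF}
Let $G_1$ be a split reductive group over $k$, and let $f=\otimes f_u$ be a test function on $G_1(\A)$ or on a Brylinski--Deligne cover. Suppose that $f_\infty$ is spherical, and that $f_u$ is supported on regular elliptic elements at two finite places. Then
\[
\int_{G_1(k)\backslash G_1(\A)^1}\sum_{\gamma\in G_1(k)}f(x^{-1}\gamma x)\,dx=\sum_\tau a(\tau)\operatorname{tr}\tau(f).
\]
The $\tau$ are the unitary representations that occur in the discrete spectrum or in representations induced from the discrete spectra of Levi subgroups. In the linear case $a(\tau)=1$ for one-dimensional automorphic $\tau$. At a fixed level $K_f$, the sum of $|a(\tau)|\dim\tau^{K_\infty K_f}$ over the $\tau$ with archimedean parameter of norm at most $t$ grows at most polynomially in $t$.
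\end{theorem}

The hypothesis at real places in \cite{Li14} is vacuous here. The last assertion is the bound of \cite{Mul89,Ji98} for arithmetic groups, applied to $G_1$ and its Levi subgroups. It applies to covers because they split at complex places, so that genuine forms of fixed level are forms on arithmetic subgroups of the linear group.

Give $[G_\ad]=G_\ad(k)\backslash G_\ad(\A)$ volume $1$. Let $R\subset G$ be an anisotropic maximal torus and $\phi$ a test function on $(G/R)(\A)$. The usual pre-stabilization \cite{Kot86}, applied to $G^+$, reads
\begin{equation}\label{Prestab}
\int_{[G_\ad]}\sum_{g\in(G/R)(k)}\phi(x^{-1}g)\,dx=\sum_{\kappa\in\pi_0((\widehat{R^+})^\Gamma)}\int_{(G/R)(\A)}\langle\kappa,\inv g\rangle\phi(g)\,dg .
\end{equation}
Here $dg$ is the Tamagawa measure. When $G/R$ is viewed as a fiber of a characteristic map, $dg$ is the product of the local fiber measures, with positive convergence factors that depend only on the Galois module $X^*(R)\otimes\mathbb Q$. The group of $\kappa$'s injects into $\widehat R^\Gamma$. By \eqref{Cox} it is trivial if the image of $\Gamma$ in $W$ contains a Coxeter element.

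\section{Theta representations}\label{Theta}

In this section we prove \eqref{GermIntro} for simply connected $G$. Let $\Theta^\av$ be the mean of the characters of the theta representations of $\oG$. It is also the $G_\ad(F)$-average of any one of them.

\subsection{Transfer factors}

Let $\dot w_*=w_1(1)\cdots w_r(1)$. The elements $\prod_ix_i(a_i)w_i(1)$ form Steinberg's section $\sigma$ of $\chi$ \cite{Ste65}, and the same formula defines a lift $\bar\sigma$ to the cover. Every element of $U\dot w_*U$ is $U$-conjugate to a point of the section \cite{Ste65,HL12}. This remains true in the cover, as the lifts of unipotent subgroups are canonical.

\begin{definition}
For regular $\gamma\in G(F)$, a lift $\bar\gamma$, and $\delta\mapsto\gamma$, define $\Delta(\delta,\bar\gamma)\in\mu_n$ by
\[
\Delta\big(g\delta_1,\ \xi\cdot\Ad_{\delta_1}(g)\bar\sigma(a)\big)=\xi\qquad(\xi\in\mu_n,\ \delta_1\mapsto\sigma(a)).
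\]
If $b\in\CC_s(F)$ corresponds to $\delta$, let $I_b(f)$ be the integral of $\Delta(\delta,\bar\gamma)f(\bar\gamma)$ over the fiber of $\iota b$. Put
\[
D_s(f)=\int_{\CC_s(F)}I_b(f)\,db,\qquad D(\bar\gamma)=\sum_{\delta\mapsto\gamma}\Delta(\delta,\bar\gamma)\frac{d'(\delta)}{d(\gamma)}.
\]
\end{definition}

The Jacobian of $\iota:\CC_s\to\CC$ has absolute value $|N|\,d(\gamma)/d'(\delta)$. So the distribution $\sum_{s\in A_0}D_s$ is a positive multiple of the function $D$.

For a standard Levi subgroup $M$, let $\Lambda_M\subset T^\flat$ consist of the elements $z$ lying over $y(\varpi^n)$, where $y$ is a central cocharacter of $M$. It is central in $\oM$. Put $z'=(ny)(\varpi)\in T'(F)$; this is central in $M'$.

\begin{lemma}\label{TF}$ $
\begin{enumerate}
\item $\Delta$ is $G_\ad(F)$-invariant, locally constant, and equal to $1$ on $U\dot w_*U$.
\item If $X\in\g(F)$ is regular and near $0$, with centralizer $R$, and $\zeta\in A^+_R(F)$, then $\Delta(\zeta\exp X,\oexp X)=\langle\kappa_\zeta,\inv X\rangle$. Here $\exp X$ is taken in $R'$.
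\item $\Delta(\delta,t)=1$ for regular $t\in T^\flat$.
\item $\Delta(z'\delta,z\bar m)=\Delta(\delta,\bar m)$ for $z\in\Lambda_M$ and $\bar m\in\oM$, if $\bar m$ and $z\bar m$ are regular in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{Stable}(1), $\Delta$ is invariant under the maps $\Ad_\delta(g)$, and hence under $G_\ad(F)$. This also gives its value on $U\dot w_*U$. Applying Proposition \ref{Stable}(2) to the $n$-th power of $\exp(X/n)$ gives
\begin{equation}\label{AdExp}
\Ad_{\exp X}(g)\oexp X=\oexp(gXg^{-1}).
\end{equation}
So $\Delta(\delta\exp X,\bar\gamma\oexp X)/\Delta(\delta,\bar\gamma)$ is unchanged by stable conjugation. For $\bar\gamma=\bar\sigma(a)$ and small $X$ it is $1$, since every element near $\bar\sigma(a)$ is conjugate to a point of $\bar\sigma$. This proves (1).

We have $x_{-\alpha}(-1)=x_\alpha(-1)w_\alpha(1)x_\alpha(-1)$. So $\prod_ix_{-\alpha_i}(-1)$ lies in $U\dot w_*U$, and $\bar\sigma(\chi(1))=\oexp e$ for a regular nilpotent $e$. Hence $\Delta(\cdot,\oexp X_0)=1$ for $X_0$ near $e$ on a Kostant section through $e$. Now (2) follows from \eqref{AdExp} and Proposition \ref{Stable}(2),(4), with $M=G$.

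By \eqref{Cox}, $1-w_*:S\to T$ is an isomorphism. So for $\bar t\in\oT$ there are unique $x\in S(F)$ and $\xi(\bar t)\in\mu_n$ with $\bar t\dot w_*=\xi(\bar t)\cdot{}^x\dot w_*$. Suppose that $\bar t=z\in T^\flat$. By \eqref{Cox} for $G'$ we have $x\in\iota S'(F)$, so each $\alpha_i(x)$ is an $n_i$-th power. Then ${}^x\dot w_*=\prod_ih_i(\alpha_i(x))w_i(1)$ lies in $T^\flat\dot w_*$, and so equals $z\dot w_*$. Moreover $x$ centralizes $\oT$. Therefore $\xi(z\bar t)=\xi(\bar t)$ for all $\bar t$.

Let $J$ index the simple roots of $M$, and consider a regular element $\bar m=\bar t\prod_{i\in J}x_i(a_i)w_i(1)$. For each $j\notin J$ insert $x_{-\alpha_j}(-1)$ in position $j$. This multiplies $\bar m$ by an element of the unipotent radical of the opposite parabolic, so the result is conjugate to $\bar m$. The result also lies in $U\bar t\dot w_*U$. By (1), $\Delta(\delta,\bar m)=\xi(\bar t)$ for every $\delta$. This proves (3), and (4) for these $\bar m$. By Steinberg's theorem for $M$ they meet every regular stable class of $M(F)$. Since $\kappa_{z'}=1$, Proposition \ref{Stable}(2),(4) gives (4) in general.
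\end{proof}

For a function $f'$ on $G'^+$ and $b\in\CC_s$, write $I'_b(f')$ for the fiber integral. Let $1_{G(\oo)}$ denote the anti-genuine unit function.

\begin{lemma}\label{FL}
If $F/\mathbb Q_p$ is unramified and $p$ is large in terms of $\Phi$ and $n$, then $I_b(1_{G(\oo)})=I'_b(1_{G'^+(\oo)})$ whenever $\iota b$ is regular.
\end{lemma}

\begin{proof}
Both sides vanish unless $b$ is integral, so assume it is. Let $\gamma=\sigma(\iota b)$; its lift $\bar\sigma(\iota b)$ lies in the split copy of $G(\oo)$. Let $\delta\mapsto\gamma$ correspond to $b$, with topological Jordan decompositions $\delta=\delta_0\exp X$ and $\gamma=\gamma_0\exp X$. Let $M$ be the centralizer of $\gamma_0$. By \cite[Proposition 7.1]{Kot86}, $M$ is unramified, and each stable conjugate of $\gamma$ in $G(\oo)$ is $G(\oo)$-conjugate to $\gamma_0\exp(gXg^{-1})$ for some $g\in(M/R)(F)$ with $gXg^{-1}\in\mathfrak m(\oo)$. By \eqref{AdExp} and Proposition \ref{Stable}(2),(4), the value of $\Delta$ at the split lift of this element is $\langle\kappa_{\delta_0},\inv g\rangle$.

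As $\gamma$ lies on the Steinberg section, the reduction of $X$ is regular nilpotent in $\mathfrak m$. So $X$ is $M(\oo)$-conjugate to a point of an integral Kostant section. Thus $I_b(1_{G(\oo)})/\operatorname{vol}G(\oo)$ is the $\kappa_{\delta_0}$-fiber integral of $1_M$ at $X$. In the same way $I'_b(1_{G'^+(\oo)})/\operatorname{vol}G'(\oo)$ is the fiber integral of $1_{M_2}$ at $X$, where $M_2$ is the centralizer of $\delta_0$ in $G'$.

We have $\kappa_{\delta_0}(\alpha^\vee)=1$ exactly when $\alpha'(\delta_0)=1$. So the endoscopic group of $M$ given by $(R,\kappa_{\delta_0})$ has root datum isogenous to that of the unramified group $M_2$, and the datum is unramified. Now apply Theorem \ref{Endo}(2), and note that $\operatorname{vol}G(\oo)=\operatorname{vol}G'(\oo)$.
\end{proof}

\subsection{A comparison of trace formulas}

We return to an arbitrary $F$. Choose a totally imaginary number field $k\supset\mu_n$ and a place $v$ with $k_v=F$.

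\begin{proposition}\label{Virtual}
For each $s\in A_0$ the distribution $D_s$ is a virtual character of $\oG$. Hence so is $D$.
\end{proposition}

\begin{proof}
\emph{Test functions.} Let $\Sigma$ be a finite set of places containing $v$, the infinite places, and those where Lemma \ref{FL} does not apply. For each finite $u\in\Sigma\setminus\{v\}$ choose $b_u\in\CC_s(k_u)$ with $\iota b_u$ regular. After enlarging $\Sigma$ we can arrange that each conjugacy class of $W$ occurs at least twice as the Frobenius class of an unramified torus attached to some $b_u$. This is possible because, by Lang's theorem, $\det$ is surjective on the integral points of an unramified maximal torus.

Let $C_u$ be a small compact open neighborhood of $\iota b_u$. By Lemma \ref{TF}(1) there are $f_u$, supported over a small neighborhood of $\sigma(\iota b_u)$, and $f'_u\geq0$ on $G'^+(k_u)$, supported near the Steinberg section over $\CC_s(k_u)\cap\iota^{-1}C_u$, such that
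\[
I_b(f_u)=I'_b(f'_u)=1_{C_u}(\iota b)\qquad(b\in\CC_s(k_u)).
\]
Outside $\Sigma$ take the unit functions.

Let $h'\ge0$ be a spherical test function on $G'(k_\infty)$ with $h'(1)>0$ and $\int h'=1$. By the spherical Paley--Wiener theorem there is a spherical test function $h$ on $G(k_\infty)$ with the same Abel transform, where we identify $Y'\otimes\mathbb R=Y\otimes\mathbb R$. For $\ell\ge1$ put $f_\infty=h^{*\ell}$. The symmetric space of $G'^+(k_\infty)$ is the product of that of $G'(k_\infty)$ with a Euclidean space. Put $f'_\infty=h'^{*\ell}\otimes\beta$, where $\beta\ge0$ has small support and $\beta(0)=1$. Over $\C$ the fiber integral of a spherical function is its Abel transform. So $I_b(f_\infty)=I'_b(f'_\infty)$, up to a constant independent of $\ell$.

Let $\mu_\ell$ be the positive measure on $\CC_s(F)$ which gives $b\in\CC_s(k)$ the mass $\prod_{u\ne v}I'_b(f'_u)$, formed with the convergence factors of \eqref{Prestab}. These factors are the same for $R$ and $R'$.

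\emph{The linear group.} Any $\psi\in C_c^\infty(\CC_s(F))$ has the form $b\mapsto I'_b(f'_v)$, with $f'_v$ supported where $\det$ is close to $s$. Apply Theorem \ref{STF} to $f'$. The determinant of a contributing element is a unit with all absolute values close to $1$, hence a root of unity. It is close to $s$ at $v$, hence equal to $s$. By \eqref{Prestab} and the Coxeter places, the geometric side is a constant times $\mu_\ell(\psi)$.

On a nontrivial irreducible unitary spherical representation, $h'$ acts on the spherical vector by a scalar of absolute value less than $1$. By dominated convergence and strong approximation, only the characters $\eta\circ\det$ survive on the spectral side as $\ell\to\infty$. By Poisson summation on $S'$, their sum is a constant times the integral of $f'$ over $\det=s$. So there is $C>0$ with
\begin{equation}\label{Equi}
\lim_{\ell\to\infty}\mu_\ell(\psi)=C\int\psi(b)\,db .
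\end{equation}

Let $f_v$ be any test function on $\oG$. The function $\psi(b)=I_b(f_v)$ has compact support, is bounded by Harish-Chandra's estimate for orbital integrals, and is locally constant off a closed null set. As the $\mu_\ell$ are positive, \eqref{Equi} holds for this $\psi$ too, and the limit is $C\,D_s(f_v)$.

\emph{The geometric side for the cover.} Put
\[
J_\ell(f_v)=\int_{[G_\ad]}\sum_{\gamma\in G(k)}f(x^{-1}\gamma x)\,dx .
\]
Suppose that the $G_\ad(k)$-class of $\gamma$ contributes, and let $R$ be its centralizer. The image of $\Gamma$ in $W$ meets every conjugacy class, so it is $W$. We claim that the $A_R$-torsor $\mathcal T=\{\delta:\iota\delta=\gamma,\ \det\delta=s\}$ has a $k$-point.

Since the contribution is nonzero, $(R/Z(G))(k_u)$ fixes the lifts of $\gamma$ at every place $u$. If $R$ splits at $u$, then \eqref{Rel} shows that $\gamma\in\iota R'(k_u)$, and so $\mathcal T(k_u)\neq\emptyset$. By Chebotarev's theorem $\mathcal T$ is trivial over the splitting field of $R$. It is therefore given by a cocycle $z$ of $W$ with values in $A\cong\bigoplus_i(\Z/n_i)\alpha_i^\vee$. By the choice of the $b_u$, this cocycle is a coboundary on every cyclic subgroup. So we may assume that $z(w_*)=0$, and we have $z(s_i)=e_i\alpha_i^\vee$ for some integers $e_i$. Then $\sum_ie_i\,s_1\cdots s_{i-1}\alpha_i^\vee=0$ in $A$. By unitriangularity $z(s_r),z(s_{r-1}),\dots,z(s_1)$ vanish in turn. This proves the claim.

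So exactly $\#A^W$ points $b\in\CC_s(k)$ lie over $a=\chi(\gamma)$. For each of them apply \eqref{Prestab} to $\phi(g)=f(\Ad_\delta(g)\bar\sigma(a))$. This is a test function, because the lift in Proposition \ref{Stable} extends over the ring of integers at almost all places. By parts (1) and (3) of that proposition, the left side of \eqref{Prestab} is the contribution of $\chi^{-1}(a)$ to $J_\ell(f_v)$. On the right only $\kappa=1$ occurs. By Lemma \ref{FL}, $J_\ell(f_v)$ is a constant times $\mu_\ell(b\mapsto I_b(f_v))$. Hence $J_\ell(f_v)\to C'D_s(f_v)$ with $C'\ne0$.

\emph{The spectral side for the cover.} The integral $J_\ell(f_v)$ is a finite average of the integrals of Theorem \ref{STF} for conjugates of $f$ under $G_\ad(\A)$. The conjugating elements can be chosen trivial at infinity and independent of $f_v$ and $\ell$. So
\[
J_\ell(f_v)=\sum_ja_j\,z_j^\ell\operatorname{tr}\tau_j(f_v),
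\]
where the $\tau_j$ are irreducible representations of $\oG$, the $z_j$ are eigenvalues of $h$, and $a_j,z_j,\tau_j$ do not depend on $f_v$ or $\ell$. The sum converges absolutely. At a fixed level only finitely many terms have $|z_j|\ge\frac12$. If a finite sum $\sum_{|z|\ge1}c_zz^\ell$ converges as $\ell\to\infty$, then it is the constant $c_1$. Hence $C'D_s=\sum_{z_j=1}a_j\tau_j$.
\end{proof}

\subsection{Jacquet modules}

For a standard Levi subgroup $M$, let $\theta_M$ be the positive character $\prod_{\alpha\in\Phi^+\setminus\Phi_M}|\alpha|^{-1/(2n_\alpha)}$ of $M(F)$. Thus $\theta_T$ is the character with exponent $-\nu$.

\begin{lemma}\label{Jacquet}
The virtual character $r_MD$ is given by the function
\[
D_M(\bar m)=\theta_M(m)\sum_{\delta\mapsto m}\Delta(\delta,\bar m)\frac{d'_{M'}(\delta)}{d_M(m)},
\]
and $\Lambda_M$ acts on each of its terms by $\theta_M$.
\end{lemma}

\begin{proof}
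On the open set in \eqref{Cass} we have $d\cdot D=d_M\cdot D_M$. The conjugation map from the product of $G(F)$ with this set to $\oG$ is a submersion. So for a test function $\phi$ supported in this set there is a test function $f$ on $\oG$ with $\int fE=\int\phi\,(d/d_M)E$ for all genuine invariant locally integrable $E$. Taking for $E$ first the irreducible characters and then $D$, we get $r_MD(\phi)=D(f)=\int\phi D_M$.

Now let $\phi$ be arbitrary, and let $\phi_z$ be its translate by $z\in\Lambda_M$. By Lemma \ref{TF}(4), $\int\phi_zD_M=\theta_M(z)\int\phi D_M$. On the other hand $z\mapsto r_MD(\phi_z)$ is a finite combination of characters of $\Lambda_M$. The two functions of $z$ agree on a translate of an open cone, hence everywhere.
\end{proof}

\begin{lemma}\label{ThetaJacquet}
For each theta representation $\Theta$, the module $r_T\Theta$ is irreducible, and
\[
r_TD=\frac{N^2}{\dim\pi}\,r_T\Theta^\av .
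\]
On the elliptic set of $\oM$, the character of $\theta_M^{-1}r_M\Theta$ agrees up to sign with that of an irreducible square-integrable representation of $\oM/\Lambda_M$ with the same cuspidal support. Distinct $\Theta$ give distinct cuspidal supports.
\end{lemma}

\begin{proof}
By Lemma \ref{TF}(3), $D_T$ is supported on $\mu_nT^\flat$ and equals $N^2\theta_T$ on $T^\flat$. So it is $N^2/\dim\pi$ times the mean of the irreducible representations of $\oT$ on which $T^\flat$ acts by $\theta_T$. These are the conjugates $w_0\pi$ of the exceptional representations by the longest element.

Since $\nu$ is regular, the representations $w\pi$, for $w\in W$ and $\pi$ exceptional, are pairwise distinct. So each occurs in the Jacquet module of exactly one irreducible representation of $\oG$, with multiplicity one. For $w_0\pi$ that representation is $\Theta(\pi)$. Thus $\Theta(\pi)$ occurs in $D$, and all of $r_T\Theta(\pi)$ occurs in $r_TD$. This forces $r_T\Theta(\pi)=w_0\pi$, and gives the formula.

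Let $\rho=\sum_{L\subset M}(-1)^{\operatorname{rank}\Phi_L}i_Lr_L\Theta$, summed over the standard Levi subgroups of $M$. It equals $\pm r_M\Theta$ on the elliptic set. By the geometric lemma $r_T\rho=w_Mw_0\pi$, where $w_M$ is the longest element for $M$. By regularity $\rho$ is irreducible, and by Casselman's criterion $\theta_M^{-1}\rho$ is square-integrable. The last assertion holds because the $w\pi$ are distinct.
\end{proof}

If $E$ transforms under $\Lambda_M$ by $\theta_M$, we write $\|E\|^2=\langle\theta_M^{-1}E,\theta_M^{-1}E\rangle$.

\begin{lemma}\label{Norm}
For every standard Levi subgroup $M$ we have $\|D_M\|^2\le\|D_T\|^2=N^2|N|$.
\end{lemma}

\begin{proof}
The image of $T^\flat$ has index $N^2/|N|$ in $T(F)$, which gives the equality.

Let $J$ index the simple roots of $M$, and put $N_M=\prod_{j\notin J}n_j$. Let $R$ be an elliptic maximal torus of $M$, and let $W_R$ be the group of $F$-points of its Weyl group in $M$. Since $H^1(F,M)=1$, the classes $\gamma_1$ in the $M$-stable class of a regular $\gamma\in R(F)$ are indexed by $H^1(F,R)$. This is a quotient of $H^1(F,R_{M,\rm sc})=(\Z\Phi_M^\vee)_\Gamma$.

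Suppose that $\delta\mapsto\gamma$ and $\zeta\in A_R^+(F)$. By Proposition \ref{Stable}(2),(4), the ratio $\Delta(\zeta\delta,\bar\gamma_1)/\Delta(\delta,\bar\gamma_1)$ is a constant times the character $\kappa_\zeta$ of this group. Its sum over $\gamma_1$ vanishes unless $\kappa_\zeta$ is trivial on $\Phi_M^\vee$. There are $NN_M$ such $\zeta$, and they do not change $d'_{M'}(\delta)$. Therefore
\begin{equation}\label{NormOne}
\|D_M\|^2\le NN_M\sum_R\frac{\#H^1(F,R)}{\#W_R}\Mean_{\gamma\in R(F)}\sum_{\delta\mapsto\gamma}d'_{M'}(\delta)^2 .
\end{equation}
Here $R$ runs over the stable classes of elliptic tori of $M$. These correspond bijectively to those of $M'^+$. The mean in \eqref{NormOne} equals
\[
\frac{\#A_R(F)}{[R(F):\iota R'(F)]}\sum_{s\in A_0}\ \Mean_{\delta\in R'^+(F),\ \det\delta=s}d'_{M'}(\delta)^2,
\]
where an empty mean is $0$.

By local duality, the kernel of $H^2(F,R')\to H^2(F,R)$ has order $[X^*(M'):X^*(M)]=N_M$. Tate's formula gives $\#H^0(F,A_R)\,\#H^2(F,A_R)=|N|\,\#H^1(F,A_R)$. So the long exact sequence of $\iota$ yields
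\[
\frac{\#H^1(F,R)\,\#A_R(F)}{[R(F):\iota R'(F)]}=\frac{|N|}{N_M}\,\#H^1(F,R').
\]
Thus $\|D_M\|^2\le N|N|\sum_{s\in A_0}P(s)$, where for $s\in S'(F)$
\[
P(s)=\sum_R\frac{\#H^1(F,R')}{\#W_R}\Mean_{\delta\in R'^+(F),\ \det\delta=s}d'_{M'}(\delta)^2 .
\]
The function $P$ factors through a finite quotient of $S'(F)$. We have $\#H^1(F,R')=[S'(F):\det R'^+(F)]\,\#H^1(F,R'^+)$. So for a character $\eta$ of this quotient, the mean of $P\eta$ is the elliptic pairing $\langle\eta\circ\det,1\rangle$ on $M'^+(F)$. By the orthogonality of the twists of the Steinberg representation, this is $1$ if $\eta=1$ and $0$ otherwise. Hence $P=1$, and $\#A_0=N$ gives the result.
\end{proof}

\subsection{The germ of the character}

\begin{proposition}\label{Germ}
We have $\Theta^\av=N^{-2}(\dim\pi)\,D$. For regular $X$ near $0$,
\[
\Theta^\av(\oexp X)=\frac{\dim\pi}{N\,\#W}\sum_{\kappa\in\KK}\#W_\kappa\;m_\kappa\,E_\kappa(X).
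\]
\end{proposition}

\begin{proof}
Put $\Xi=(N^2/\dim\pi)\Theta^\av$ and $E=D-\Xi$. By Proposition \ref{Virtual}, $E$ is a virtual character. We show that $r_ME=0$ by induction on $M$. The case $M=T$ is Lemma \ref{ThetaJacquet}.

By regularity, the irreducible representations of $\oM$ with the cuspidal support of some $r_M\Theta$ have nonzero Jacquet modules along $T$, which share no constituent with that of any other irreducible representation. Since $r_TE=0$, none of them occurs in $r_ME$. By Lemma \ref{ThetaJacquet} and Theorem \ref{Ell}(1), $r_ME$ is orthogonal to $r_M\Xi$, and $\|r_M\Xi\|$ does not depend on $M$. So by Lemma \ref{Norm}
\[
\|r_ME\|^2=\|D_M\|^2-\|r_M\Xi\|^2=\|D_M\|^2-\|D_T\|^2\le0 .
\]
Lemma \ref{Vanish} gives $r_ME=0$. The case $M=G$ is the first assertion.

Let $X$ have centralizer $R$. The $\delta\mapsto\exp X$ are the elements $\zeta\exp X$ with $\zeta\in A_R^+(F)$. Since $\alpha'(\zeta)$ and $\kappa_\zeta(\alpha^\vee)$ are roots of unity of the same order, for small $X$ we have
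\[
\frac{d'(\zeta\exp X)}{d(\exp X)}=m_{\kappa_\zeta}\prod_{\alpha:\ \kappa_\zeta(\alpha^\vee)\ne1}|\alpha(X)|^{-1/2}.
\]
A $W$-orbit in $A^+$ over $\kappa$ is isomorphic to $W/W_\kappa$. So its $F$-points in $A_R^+$ are the points of $\mathfrak c_\kappa(F)$ over the image of $X$. By Lemma \ref{TF}(2) the orbit contributes $m_\kappa E_\kappa(X)$ to $D(\oexp X)$. Finally, summing over the orbits is the same as summing over $\kappa\in\KK$ with weight $N\,\#W_\kappa/\#W$.
\end{proof}

\section{Computation of the wave front set}\label{Comp}

It remains to locate the functions $E_\kappa$ in the local character expansion. The cover plays no role in this.

\begin{proposition}\label{Support}
For every $p$-adic field $F$ and every $\kappa\in\KK$, the function $E_\kappa$ is a linear combination of the $\hat I_\OO$ with $\OO\subset\OO_\kappa$.
\end{proposition}

Together with Proposition \ref{Germ} this gives the main theorem.

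\begin{theorem}\label{Main}
Let $\oG$ be any $n$-fold Brylinski--Deligne cover of a split connected reductive group over any $p$-adic field containing $\mu_n$, and let $\Theta$ be a theta representation. Then \eqref{GermIntro} holds, the stable orbits containing some $\OO$ with $c^\av_\OO\ne0$ are exactly the $\OO_\kappa$ with $\kappa\in\KK$, and
\[
\WF^s(\Theta)=\OO_{\rm Spr}(j_{W_\nu}^W\sgn).
\]
\end{theorem}

\subsection{Proof of Proposition \ref{Support}}

We start with the complex case.

\begin{lemma}\label{Complex}
Over $\C$, the function $E_\kappa$ is a nonzero multiple of $\hat I_{\OO_\kappa}$.
\end{lemma}

\begin{proof}
By \cite[\S8]{HK84}, the restriction of $\hat I_\OO$ to $\mathfrak t$ is a nonzero multiple of $\sum_ip_i\bar p_i/\prod_{\alpha>0}\alpha\bar\alpha$. Here $(p_i)$ is an orthonormal basis of the copy of lowest degree, in $\C[\mathfrak t]$, of the Springer representation of $\OO$ with trivial local system. By \eqref{Ekappa}, $E_\kappa$ has the same denominator, and its numerator is proportional to $\sum_{w\in W}w(q\bar q)$, where $q=\prod_{\alpha\in\Phi^+\cap\Phi_\kappa}\alpha$. The polynomial $q$ generates $j_{W_\kappa}^W\sgn$ in its lowest degree. This representation has trivial local system \cite{Lus09}, because $\Phi_\kappa^\vee$ is the root system of a semisimple centralizer in the dual group. Schur's lemma finishes the proof.
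\end{proof}

Let $k$ and $v$ be as in Section \ref{Theta}. For $f\in C_c^\infty(\g(\A))$ and $t>0$ put $f_t(X)=f(t^{-1}X)$, where $t$ is embedded at the infinite places. Let $\|t\|$ be its idelic norm. Write
\[
J_G(\phi)=\int_{[G_\ad]}\sum_{X\in\g(k)}\phi(x^{-1}Xx)\,dx .
\]
This converges absolutely if $\phi$ is a Schwartz function supported on regular elliptic elements at one finite place \cite{Cha02}, and \eqref{Prestab} then applies to each stable class.

\begin{lemma}\label{Nilp}
Let $f=\otimes f_u$ be the unit function outside a finite set $\Sigma$ containing the infinite places. Suppose that $\hat f_u$ is supported on regular elliptic elements at two finite places. Then for small $t$
\[
J_G(\widehat{f_t})=\sum_Xa(X)\,\|t\|^{\frac12\dim G\cdot X}\prod_{u\in\Sigma}I_X(f_u).
\]
Here $X$ runs over finitely many nilpotent elements of $\g(k)$, $I_X$ is the orbital integral under $G_\ad(k_u)$, the $a(X)$ do not depend on $t$, and $a(0)\neq0$.
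\end{lemma}

\begin{proof}
By Poisson summation we may replace $\widehat{f_t}$ by $f_t$ in the integrand. For small $t$ only nilpotent elements remain, since $\mathfrak c(k)$ is discrete in $\mathfrak c(\A)$. At the two given places, the constant terms of all conjugates of $f_u$ along proper parabolic subalgebras vanish, being the Fourier transforms of those of $\hat f_u$. So Arthur's truncation has no effect, and the integral is his unipotent distribution for $G_\ad$, evaluated at a test function that extends $f_t\circ\log$.

By \cite[Theorem 8.1]{Art85} this distribution is a combination of the weighted orbital integrals $J_M$, over $k_\Sigma$, of rational unipotent elements of Levi subgroups $M$. The coefficient of the identity for $M=G$ is a volume. Apply the splitting formula \cite[\S18]{Art05} so as to separate the two places. For $M\ne G$ every term then involves a proper constant term at one of them, and vanishes. The terms with $M=G$ are ordinary orbital integrals, and their homogeneity gives the formula.
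\end{proof}

\begin{proof}[Proof of Proposition \ref{Support}]
\emph{Reduction to semisimple $H$.} After conjugating $\kappa$, we may assume that $\Phi\cap\mathbb Q\Phi_\kappa$ is the root system of a standard Levi subgroup $L$. At $G$-regular points the Kostant sections of $L$ and $G$ are conjugate. By parabolic descent $E_\kappa(\phi)$ is a positive multiple of $E^L_\kappa(\phi_L)$, where $\phi_L$ is the constant term. Constant terms commute with the Fourier transform. For a nilpotent orbit $\OO$ of $L$, the distribution $f\mapsto I_\OO(f_L)$ is an invariant measure on the rational points of the induced orbit. Over $\C$ this shows, by Lemma \ref{Complex}, that $\OO^L_\kappa$ induces to $\OO_\kappa$. Over $F$ it then reduces the proposition to the derived group of $L$. So assume that $H$ is semisimple. Put $e=\#\Phi-\#\Phi_\kappa=\dim\OO_\kappa$.

\emph{Test functions.} Let $f_v\in C_c^\infty(\g(F))$ satisfy $I_\OO(f_v)=0$ for all $\OO\subset\OO_\kappa$. It suffices to show that $E_\kappa(\hat f_v)=0$. We complete $f_v$ to a function $f=\otimes f_u$, and write $\phi=\hat f$.

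At each infinite place choose $f_u$ with $I_{\OO_\kappa}(f_u)\ne0$ and vanishing on the other nilpotent orbits of dimension $e$. By Lemma \ref{Complex}, $E_\kappa(\phi_u)\ne0$.

At two auxiliary finite places $u$ choose a $G$-regular $b_u\in\mathfrak c_\kappa(k_u)$ whose torus $R_u$ is the unramified Coxeter torus of $H$. It is anisotropic. Choose $\phi_u$ supported over a small neighborhood in $\mathfrak c(k_u)$ of the image of $b_u$, so that there its fiber integral weighted by $\kappa'\in\widehat{R_u}^\Gamma$ is $1$ for $\kappa'=\kappa_{b_u}$ and $0$ otherwise. This is possible by Fourier inversion on $H^1(k_u,R_u)$. Let $\Omega=\operatorname{Stab}_W(\kappa)/W_\kappa$. Then $b\mapsto I_b^\kappa(\phi_u)$ is the characteristic function of a neighborhood of $\Omega b_u$. In particular $E_\kappa(\phi_u)\ne0$.

Let $\Sigma$ contain all these places and those where Theorem \ref{Endo}(2) does not apply or the unit function is not self-dual. At the remaining places of $\Sigma$ take any $\phi_u$ with $E_\kappa(\phi_u)\ne0$. Outside $\Sigma$ take the unit function.

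By Theorem \ref{Endo} each finite $\phi_u$ has a transfer $\phi_u^H$. At the auxiliary places we take it supported on regular elements with Coxeter centralizer. Outside $\Sigma$ it is a multiple of the unit function, and the product of these multiples converges because $G$ and $H$ are semisimple. Over $\C$ the fiber integral maps $C_c^\infty(\mathfrak h)$ onto $C_c^\infty(\mathfrak t)^{W_\kappa}$ \cite{Bou94}. It is a constant term, so it commutes with the Fourier transform. Hence $\phi$ has a transfer $\phi^H=\widehat{f^H}$ with $f^H\in C_c^\infty(\mathfrak h(\A))$. By scaling, $\|t\|^{e/2}\widehat{f_t^H}$ is a transfer of $\widehat{f_t}$.

\emph{Comparison.} Expand $J_G(\widehat{f_t})$ by \eqref{Prestab} as a sum over pairs $(a,\kappa')$ with $a\in\mathfrak c(k)$. By the auxiliary places only $W$-conjugates $\kappa'$ of $\kappa$ contribute. As $\kappa'$ lifts to $(\widehat{R^+})^\Gamma$, the Galois group acts through $W_{\kappa'}$. So the contributing pairs correspond to the $\Omega$-orbits of contributing points $b\in\mathfrak c_\kappa(k)$, and these orbits are free. In the expansion for $H$ only the trivial character occurs, because of the Coxeter tori. Therefore
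\[
J_G(\widehat{f_t})=C\,\|t\|^{e/2}J_H(\widehat{f^H_t})
\]
with $C\ne0$ independent of $t$. Apply Lemma \ref{Nilp} to both sides and compare the coefficients of $\|t\|^{e/2}$. Since $f_u^H(0)=\int\phi_u^H$ is a nonzero multiple of $E_\kappa(\phi_u)$, we obtain
\[
\sum_{\dim G\cdot X=e}a(X)\prod_{u\in\Sigma}I_X(f_u)=C'\prod_{u\in\Sigma}E_\kappa(\phi_u),\qquad C'\ne0 .
\]
Each $X$ is defined over $k$, so its stable orbit is the same at all places. If this orbit is $\OO_\kappa$, the factor at $v$ vanishes. If not, the factors at infinity vanish. So the left side is zero. On the right, every factor with $u\ne v$ is nonzero. Hence $E_\kappa(\hat f_v)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}\label{End}

Now $G$ is any split connected reductive group. The pullback of $\oG$ to $G_{\rm sc}(F)$ is the cover attached to $Q$ \cite{BD01}. Its image is normal in $\oG$, and together with the center it generates a subgroup of finite index. So $\Theta$ restricts to a finite direct sum of irreducible representations. Each is a quotient of the principal series of an exceptional representation $\pi_{\rm sc}$, and so is a theta representation.

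By Lemma \ref{ThetaJacquet} all exponents of $\Theta$ restrict to $-\nu$. Hence $r_T\Theta=w_0\pi$, and the number of summands is $\dim\pi/\dim\pi_{\rm sc}$. Near $0$ the character of $\Theta$ is constant along the center of $\g$. Averaging over $G_\ad(F)$ and applying Proposition \ref{Germ}, we get \eqref{GermIntro}.

Fix a stable orbit $\OO^s$. By Proposition \ref{Support} and the linear independence of the $\hat I_\OO$,
\[
\sum_{\OO\subset\OO^s}c^\av_\OO\hat I_\OO=\frac{\dim\pi}{N\,\#W}\sum_{\kappa:\ \OO_\kappa=\OO^s}\#W_\kappa\;m_\kappa\,E_\kappa .
\]
Each $E_\kappa$ is strictly positive on the regular elements of $\mathfrak t(F)$. So this sum is nonzero exactly when $\OO^s$ is one of the $\OO_\kappa$.

If $\OO^s\in\WF^s(\Theta)$, then the nonzero $c_\OO$ with $\OO\subset\OO^s$ are positive by Subsection \ref{Chars}, and cannot cancel in the average. Averaging also creates no new stable orbits. So $\WF^s(\Theta)$ is the set of maximal elements of $\{\OO_\kappa:\kappa\in\KK\}$.

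Every $\kappa\in\KK$ has the form $\alpha^\vee\mapsto\exp(2\pi iQ(\alpha^\vee)\alpha(y)/n)$ for a coweight $y$. Then $\Phi_\kappa$ is the root system $\Phi_y^{Q,n}=\{\alpha:Q(\alpha^\vee)\alpha(y)\in n\Z\}$ of \cite{KOW}. For a coweight $y$, \cite[Proposition 4.1]{KOW} gives
\[
\OO_{\rm Spr}\big(j_{W(\Phi_y^{Q,n})}^W\sgn\big)\le\OO_{\rm Spr}(j_{W_\nu}^W\sgn).
\]
This is a statement about complex orbits and does not involve $F$. Equality holds for $\kappa=\exp(2\pi i\nu)\in\KK$, since then $W_\kappa=W_\nu$. This completes the proof.\qed

\begin{corollary}\label{Rational}
Suppose that $n$ is prime to the bad primes of $\Phi$, and let $p$ be arbitrary. Then $c^\av_\OO\ge0$ for every rational nilpotent orbit $\OO$. We have $c^\av_\OO>0$ if and only if, for some $\kappa\in\KK$, the orbit $\OO$ lies in $\OO_\kappa$ and meets the nilradical of a parabolic $F$-subalgebra whose Levi factor has roots $\Phi_\kappa$.
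\end{corollary}

\begin{proof}
The torsion of $\Z\Phi^\vee/\Z\Phi_\kappa^\vee$ involves only bad primes, so $\kappa$ is trivial on it. Hence $\Phi_\kappa$ is the root system of a Levi subgroup $L$, and $E_\kappa^L=1$. By the descent in the proof of Proposition \ref{Support}, $E_\kappa(\hat f)$ is a positive multiple of $f_L(0)$. This is a combination, with positive coefficients, of the $I_\OO(f)$ for exactly those $\OO\subset\OO_\kappa$ that meet the nilradical. Now apply \eqref{GermIntro}.
\end{proof}

\end{document}
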